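# On the Effective Dimension of Doubling Subsets of Euclidean Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set is doubling if each of its balls can be covered by a bounded number of balls of half the radius. Lang and Plaut asked whether every doubling subset of Hilbert space embeds with bounded distortion $D$ in a Euclidean space of bounded dimension $m$. A counterexample appeared in 2026. It left open how severe the failure is for sets of $n$ points.

We determine the worst-case growth of $m\log(2D)$ up to a fixed power: it lies between $\log\log\log n$ and $(\log\log\log n)^3$. The previous upper bound was $\log\log n$, which is sharp for general doubling metrics. In particular, a fixed dimension suffices for distortion $(\log n)^{o(1)}$, while a power of $\log\log n$ cannot be avoided. Both bounds rest on comparing packings with volumes.

## 1 Introduction

Data in a high-dimensional space often have few intrinsic degrees of freedom, and one hopes to describe them stably by a comparable number of measurements. Given a finite set $X\subset\mathbb R^d$, we look for a map $F:X\to\mathbb R^m$, not necessarily linear, such that
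$$D^{-1}|x-y|\le |F(x)-F(y)|\le |x-y|\qquad (x,y\in X).\tag{1.1}$$
We call $F$ an embedding with distortion $D$. The Johnson–Lindenstrauss lemma [11] gives $m=O(\log |X|)$ with $D=2$, whatever the structure of $X$.

Giryes, Plan and Vershynin [6] showed that a small intrinsic dimension need not permit stable measurement. They found a large packing inside a model of manifold dimension two. A volume comparison in $\mathbb R^m$ then forces two of its $N$ points to have close measurements, so noise is amplified by about $N^{1/m}$. Such an argument bounds the product $m\log D$ from below. We therefore define the *effective dimension*
$$\operatorname{ed}(X):=\min\{m\log(2D):\ \text{some } F \text{ satisfies (1.1)}\}.$$

### 1.1 The Doubling Model

A set is *$\lambda$-doubling* if each of its balls is covered by $\lambda$ balls of half the radius. Then, with $C$ depending only on $\lambda$,
$$\text{a $\rho$-separated subset of diameter at most $R\rho$, $R\ge1$, has at most $(2R)^C$ points.}\tag{1.2}$$
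This hypothesis excludes the packings used in [6]. Let $\operatorname{ed}_\lambda(n)$ be the supremum of $\operatorname{ed}(X)$ over $\lambda$-doubling Euclidean sets with at most $n$ points.

Lang and Plaut [14], and independently Gupta, Krauthgamer and Lee [9], asked in effect whether $\operatorname{ed}_\lambda(n)$ is bounded. Linear maps cannot achieve this [10], although the analogous statement for the metric $|x-y|^\alpha$, $\alpha<1$, is true [7]. A recent preprint of OpenAI [17] answers the question negatively. To our knowledge, no rate of growth has been published.

In the other direction, every doubling metric embeds in bounded dimension with distortion $O(\log^{1+\delta}n)$ [1]; see also [5, 16]. This gives $\operatorname{ed}_\lambda(n)=O(\log\log n)$. That order is optimal for general doubling metrics [9, 14]. It is also optimal for embeddings of doubling subsets of $\ell_q$ into $\ell_q^m$ when $q>2$ [2]; see also [13].

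### 1.2 Our Contribution

How fast does $\operatorname{ed}_\lambda(n)$ grow? In a fixed dimension, is a power of $\log n$ unavoidable for Euclidean sets too? Our two main theorems address these questions.

**Theorem 1.1.** *There are absolute constants $\lambda_0,c>0$ with the following property. For every $n\ge16$ there is a $\lambda_0$-doubling Euclidean set with at most $n$ points such that, for every $m$, each of its embeddings in $\mathbb R^m$ has distortion*
$$D\ge c\,(\log\log n)^{1/(7m)}.$$

**Theorem 1.2.** *For every $\lambda$ there is $C$ with the following property. Let $s$ be an integer with $2\le s\le\log\log\log n$. Every $\lambda$-doubling Euclidean set with at most $n$ points has an embedding with*
$$m\le Cs,\qquad \log D\le Cs\,(\log\log n)^{1/s}\log\log\log n.$$

The choice $s=2$ gives distortion $(\log n)^{o(1)}$ in a dimension that depends only on $\lambda$. This answers the second question negatively. The largest choice of $s$, together with Theorem 1.1, answers the first up to a fixed power.

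**Corollary 1.3.** *For $\lambda\ge\lambda_0$ and large $n$,*
$$c\log\log\log n\le \operatorname{ed}_\lambda(n)\le C_\lambda(\log\log\log n)^3.$$

Theorem 1.1 applies the argument of [6] to a packing that is not contained in the set. The packing consists of offsets between sheets, which an embedding must carry along long lines. Colored horizontal and vertical strips, and their combination with a packing contradiction, come from [17]. Our additions are tent-shaped sheets and an exponential potential, which produce the rate.

Theorem 1.2 adds perturbations orthogonal to the current derivative, as in the Nash-type construction of Tao [18]. The main new point is a dichotomy. Where $X$ is nearly invariant in the most stretched directions, it has small packings even after those directions are compressed. Where it is not, we can contract it in those directions, and the contraction pays for the perturbation.

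### 1.3 Organization

Section 2 proves both theorems. Section 2.1 prepares the lower bound, Sections 2.2–2.5 prepare the upper bound, and Section 2.6 combines the pieces. Section 3 describes what remains open.

## 2 Proofs of Theorems 1.1 and 1.2

We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $F'$ for the derivative of $F$. A $\rho$-net is a maximal $\rho$-separated subset. We use two classical results.

* **Kirszbraun's theorem [12].** A Lipschitz map from a subset of a Euclidean space to a Euclidean space extends to the whole space with the same constant.
* **Lasry–Lions regularization [15].** Let $\delta>0$. A bounded $\Lambda$-Lipschitz real function on a Euclidean space is uniformly within $\Lambda\delta$ of a $\Lambda$-Lipschitz function with the same bound whose gradient is $C\Lambda/\delta$-Lipschitz. Here $C$ is absolute.

### 2.1 A doubling set with a hidden packing

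Constants in this subsection are absolute, and its notation is local. We start with the volume bound used in [6].

**Lemma 2.1 (Minimum distance).** *Among any $N\ge2$ points in the unit ball of $\mathbb R^m$, two are at distance at most $4N^{-1/m}$.*

*Proof.* If the minimum distance is $\delta$, the open balls of radius $\delta/2$ about the points are disjoint and lie in the ball of radius $2$. ∎

Let $N$ be a large power of two, and set
$$\gamma=\frac{N^{-6}}8,\qquad \omega(b)=\Big(\frac{\gamma}{50}\Big)^{1+(1-b)/(3\gamma)},\qquad \omega_0=\omega(0).$$
Let $\zeta\in[\omega_0^2,2\omega_0^2)$ be a power of two. Put $t_0=\lceil\log_4(1/\omega_0)\rceil$ and $k=\lceil3/\omega_0\rceil$. Define scales
$$\ell_0=1,\qquad r_j=\zeta^2\ell_{j-1},\qquad \ell_j=r_j/N .$$
Take orthonormal vectors $e_j^*,e_j^\circ,e_{j,i}$, for $1\le j\le k$ and $i\in\mathbb Z/N\mathbb Z$, all orthogonal to a plane $\mathbb R^2$. We call $i$ a *color*.

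A *letter* is a pair $(t,\mathsf H)$ or $(t,\mathsf V)$ with $t\in\{0,\dots,t_0\}$. Write $w=2^t$. At level $j$, a letter displaces $u\in[0,1)^2$ in two *stages*. The first adds $\zeta\ell_{j-1}(t/t_0)e_j^*$. The second adds
$$r_j\big(e_{j,\lfloor u_2/r_j\rfloor}+e_j^\circ/N\big)\quad\text{for }\mathsf H,\qquad \frac{\operatorname{dist}(u_1,2wr_j\mathbb Z)}{w}\,e_{j,\lfloor u_1/(2wr_j)\rfloor}\quad\text{for }\mathsf V.$$
Thus $\mathsf H$ lifts horizontal strips, and $\mathsf V$ raises tents of height $r_j$ over vertical strips.

For a word $\sigma$ of length $j$, let $\Sigma_\sigma(u)$ be $u$ plus the displacements of its letters. The *tilt* $\vartheta(\sigma)$ is the sum of $w^{-2}$ over its $\mathsf V$-letters. On each half-open grid square of side $r_j$, the map $\Sigma_\sigma$ is affine, and its partial derivatives are orthogonal with
$$|\partial_1\Sigma_\sigma|^2=1+\vartheta(\sigma),\qquad |\partial_2\Sigma_\sigma|=1.$$
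Define
$$X=\{\Sigma_\sigma(u):\ \sigma\text{ has length }k,\ \vartheta(\sigma)\le3,\ u\in\zeta\ell_k\mathbb Z^2\cap[0,1)^2\}.$$

**Lemma 2.2.** *The set $X$ is $\lambda_0$-doubling for an absolute $\lambda_0$, and $\log\log|X|\le N^7$.*

*Proof.* We have $\log|X|\le Ck\log(1/\zeta)$ and $\log(1/\omega_0)\le CN^6\log N$. This gives the size bound.

The two stages of level $j$ have amplitudes at most $\zeta\ell_{j-1}$ and $2r_j$. Different choices at these stages change the coordinate along $e_j^*$ by at least $\zeta\ell_{j-1}/t_0$, and that along $e_j^\circ$ by $\ell_j$, respectively. Each of these separations exceeds $1000$ times the next amplitude bound.

Fix a ball of radius $\rho$, and consider the last stage whose amplitude bound is at least $\rho/100$. All points of $X$ in the ball make the same choices at earlier stages. Later stages move them by at most $\rho/50$ in total. The displacements up to this stage are affine on the squares of a grid of side at least $\rho/200$.

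So these points lie within $\rho/50$ of a bounded number of affine spaces of dimension at most three. If no such stage exists, they lie within $\rho/50$ of $\mathbb R^2$. In both cases boundedly many balls of radius $\rho/2$ cover them. ∎

For the rest of this subsection, suppose that $F$ satisfies (1.1) with $D\le c_0N^{1/m}$, where $c_0$ is small. Extend $F$ to a $1$-Lipschitz map of the ambient space. A word of length $j$ and tilt at most $3$ can be completed by $\mathsf H$-letters. Hence the image of its map $\Sigma_\sigma$ lies within $C\zeta\ell_j$ of $X$, and (1.1) holds on such images up to an additive error $C\zeta\ell_j$.

A *node* of level $j$ is a word $\sigma$ of length $j$ together with a grid square $Q\subset[0,1)^2$ of side $\ell_j$. Let $A$ and $B$ be the averages of $\partial_1(F\circ\Sigma_\sigma)$ and $\partial_2(F\circ\Sigma_\sigma)$ over $Q$. Then $|A|^2\le1+\vartheta(\sigma)$ and $|B|\le1$. A *child* is obtained by appending a letter and passing to a subsquare of the next level.

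**Lemma 2.3 (The hidden packing).** *Fix a node of level $j-1<k$ and tilt at most $2$, and fix $t$. Let $A^{\mathsf H}$ and $B^{\mathsf V}$ denote the corresponding vectors of its children with letters $(t,\mathsf H)$ and $(t,\mathsf V)$. Averaging over subsquares,*
$$\operatorname{avg}|A^{\mathsf H}-A|^2\ge\gamma/w^2\qquad\text{or}\qquad \operatorname{avg}|B^{\mathsf V}-B|^2\ge4\gamma.$$

*Proof.* Write $r=r_j$. Let $f^{\mathsf H},f^{\mathsf V}$ be the functions $F\circ\Sigma-u_1A-u_2B$ on $Q$, for the two extended words. Cut $Q$ into tiles of width $2Nwr$ and height $Nr$. Each tile is an array of squares of side $r/N$.

Call a row of a tile *calm* if the average of $|A^{\mathsf H}-A|$ along it is at most $1/(2N^2w)$. The averages of $f^{\mathsf H}$ over the right and left sides of a square differ by $(r/N)(A^{\mathsf H}-A)$. Also $f^{\mathsf H}$ is $C$-Lipschitz on the row. Hence $f^{\mathsf H}$ varies by at most $Cr/N$ on a calm row.

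Call a column *calm* if the average of $|B^{\mathsf V}-B|$ along it is at most $N^{-2}$. In the same way, $f^{\mathsf V}$ varies by at most $Cr/N$ on it. Call a column *central* if the tent has height at least $r-r/N$ throughout it.

Suppose that every color $i$ has a calm row and a calm central column in some tile. Let $h_i$ be a value of $f^{\mathsf H}$ on that row. Where row $i$ crosses column $i'$, the two sheets are at distance at most $2r/N$ if $i=i'$, and between $r$ and $2r$ otherwise. Comparing row $i$ with column $i'$, and column $i'$ with row $i'$, gives
$$\frac r{2D}\le \frac rD-\frac{Cr}N\le|h_i-h_{i'}|\le3r\qquad(i\ne i').$$
Lemma 2.1 then gives $D\ge N^{1/m}/24$, a contradiction.

So each tile has either a row that is not calm, or a color with no calm central column. A row occupies a fraction $N^{-2}$ of the tile, and so do the central columns of one color. By Cauchy–Schwarz, the tile average of $|A^{\mathsf H}-A|^2$ is at least $2\gamma/w^2$, or that of $|B^{\mathsf V}-B|^2$ is at least $8\gamma$. One alternative holds in at least half of the tiles. ∎

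Give each node the potential
$$\Psi=|A|^2-2\vartheta(\sigma)+\omega(|B|^2).$$
It satisfies $\Psi\le 2-\vartheta(\sigma)$.

**Lemma 2.4.** *A node of level less than $k$ with $\Psi\ge0$ has a child with potential at least $\Psi+\omega_0$.*

*Proof.* Its tilt is at most $2$. Put $a=|A|^2-2\vartheta(\sigma)$ and $b=|B|^2$. Choose $t\in\{0,\dots,t_0\}$ with
$$4\omega(b)/\gamma\le w^{-2}\le16\omega(b)/\gamma.$$
The new displacement is at most $2\zeta$ times the side of $Q$. Integrating along lines across $Q$ shows that the averages of $A^{\mathsf H},A^{\mathsf V},B^{\mathsf V}$ are within $4\zeta$ of $A,A,B$.

In the first case of Lemma 2.3, $\operatorname{avg}|A^{\mathsf H}|^2\ge|A|^2+\gamma/w^2-C\zeta$. So some $\mathsf H$-child has potential at least $a+2\omega(b)$.

In the second case, $\operatorname{avg}|B^{\mathsf V}|^2\ge b+3\gamma$, and the tilt increases by $w^{-2}$. Since $\omega$ is increasing and convex, the average potential of the $\mathsf V$-children is at least
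$$a-3w^{-2}+\omega(b+3\gamma)\ge a+(50-48)\,\omega(b)/\gamma\ge a+2\omega(b).\qquad ∎$$

### 2.2 Lowering the rank of a derivative

From now on $X\subset\mathbb R^d$ is $\lambda$-doubling with at most $n$ points, and constants depend only on $\lambda$. We may assume that $n$ is large in terms of $\lambda$, since otherwise $X$ lies in a subspace of bounded dimension. Set
$$p=\lceil4\log_2\log_2n\rceil,\qquad \eta=2^{-p},\qquad \Phi(L)=\operatorname{tr}\big[(L^{\top}L)^p\big].$$
The function $\Phi$ is convex, and left multiplication by a contraction does not increase it. We will refine a smooth map about $\log n$ times, keeping $\Phi(F')\le1$ on $X$.

**Lemma 2.5 (Smooth partitions).** *Let $Z$ be a $(\rho/2)$-net of a finite Euclidean set $Y$. Suppose that subsets of $Z$ of diameter at most $4\rho$ have at most $C$ points. Then there are smooth functions $\psi_z\ge0$, supported in $B(z,2\rho)$, such that $f=1-\sum_z\psi_z$ is nonnegative and vanishes within distance $\rho/2$ of $Y$. The derivatives of order $i\le3$ of $\psi_z$ and $f$ are bounded by $C\rho^{-i}$. Moreover, $|\nabla f|^2\le Cf/\rho^2$.*

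*Proof.* Take radial bumps $0\le\beta_z\le1$ that equal $1$ on $B(z,\rho)$. Order $Z$ and put $\psi_z=\beta_z\prod_{z'<z}(1-\beta_{z'})$. Then $f=\prod_z(1-\beta_z)$, and boundedly many bumps are active at any point. The last inequality holds for every nonnegative function whose Hessian is bounded by $C/\rho^2$. ∎

We call $(\psi_z)$ the *smooth partition at scale $\rho$*. The next lemma uses the volume comparison constructively. If $N$ points share a ball equally, each share is thick in all but a few directions. The minimization below is a form of weak optimal transport [8]. For qualitative results on removing directions by Lipschitz perturbations, see [3].

**Lemma 2.6 (Flattening).** *Let $y_1,\dots,y_N\in\mathbb R^m$, $K>0$ and $1\le j\le m$. Put $\tau=\frac K2\big(4N^2(2m)^m\big)^{-1/j}$. There are a $1$-Lipschitz map $P:\mathbb R^m\to\mathbb R^m$ and orthogonal projections $\Pi_i$ of rank greater than $m-j$ such that*
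$$|P(y_i)-y_i|\le K,\qquad |\Pi_i(P(y)-P(y_i))|\le|y-y_i|^2/\tau\quad\text{for all }y.$$

*Proof.* Let $\mu$ be the uniform probability measure on $B(0,K)$. Consider all decompositions $N\mu=\sum_i\mu_i$ into probability measures, and let $c_i$ be the mean of $\mu_i$. The possible tuples $(c_i)$ form a compact convex set. Choose a decomposition minimizing $\sum_i|y_i-c_i|^2$, and put $q_i=y_i-c_i$.

Let $U_i$ be the closed convex hull of the support of $\mu_i$. Exchanging small equal masses between $\mu_i$ and $\mu_l$ shows that
$$\langle q_i-q_l,u-u'\rangle\ge0$$
for $u,u'$ in the respective supports, and hence for $u\in U_i$, $u'\in U_l$. Therefore the map $q_i+u\mapsto q_i-u$, for $u\in U_i$, is well defined and $1$-Lipschitz. Extend it by Kirszbraun's theorem, and let $P$ be its average with the identity. Then $P$ is $1$-Lipschitz, equals $q_i$ on $q_i+U_i\ni y_i$, and satisfies $\langle P(y)-P(y'),y-y'\rangle\ge0$.

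Let $V$ be the covariance matrix of $\mu_i$. By Markov's inequality, the ellipsoid $\langle V^{-1}(u-c_i),u-c_i\rangle\le2m$ has $\mu_i$-measure at least $1/2$. Since $\mu_i\le N\mu$, comparing volumes gives
$$\det V\ge K^{2m}/\big(4N^2(2m)^m\big).$$
All eigenvalues of $V$ are at most $K^2$. So all but at most $j-1$ of them are at least $2K\tau$. Let $\Pi_i$ project onto the corresponding eigenvectors.

For $|v|\le1/(2K)$, the function $1+\langle v,u-c_i\rangle$ is a probability density with respect to $\mu_i$, with mean $c_i+Vv$. Thus $c_i+\tau e\in U_i$ for every unit vector $e$ in the range of $\Pi_i$. Taking $y'=y_i+\tau e$ above gives
$$\tau\langle P(y)-q_i,e\rangle\le\langle P(y)-q_i,y-y_i\rangle\le|y-y_i|^2.\qquad ∎$$

### 2.3 Packing where the set is nearly invariant

Fix a matrix $L$ with $d$ columns, $\|L\|\le1$ and rank at most $J$. The constant $J=J(\lambda)$ is specified in the proof of Proposition 2.14, independently of the results in between. Write
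$$S=(L^\top L)^p=\Gamma\Gamma^\top,\qquad \Gamma\in\mathbb R^{d\times J}.$$
For a standard Gaussian vector $g\in\mathbb R^J$, put $M_wf(x)=\mathbb E f(x+w\Gamma g)$. Let $f_r$ be the function of Lemma 2.5 for $X$ at scale $r$. Define
$$\kappa(x)^2=\sum_{r,w}(r/w)^2M_wf_r(x),$$
where $r\in[\eta^3,1]$ and $w\in[\eta^5,\eta^{-1}]$ run over powers of two. There are at most $Cp^2$ terms. A small value of $\kappa(x)$ means that long steps from $x$, in the directions stretched by $L$, usually end near $X$.

Since $\sqrt{f_r}$ is $C/r$-Lipschitz and vanishes on $X$, we have $\kappa\le Cp$ on $X$. By Minkowski's inequality, $\kappa$ is $Cp\eta^{-5}$-Lipschitz.

**Lemma 2.7 (A contracting field).** *There is a smooth map $b:\mathbb R^d\to\mathbb R^d$ with symmetric derivative such that $|b|,\|b'\|\le Cp^{-4}$ and $b'$ is $\eta^{-3}$-Lipschitz. For $x\in X$ it satisfies*
$$\operatorname{tr}(Sb'(x))=p^{-6}\kappa(x)^2,\qquad \|b'(x)\Gamma\|_F\le Cp^{-4}(\kappa(x)+\eta).$$

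*Proof.* Put
$$b=p^{-6}\sum_{r,w}\frac{r^2}2\int_0^1\nabla M_{w\sqrt a}f_r\,da.$$
The global bounds follow from Lemma 2.5. By the heat equation,
$$M_wf_r-f_r=\frac{w^2}2\int_0^1\operatorname{tr}\big(S\,\nabla^2M_{w\sqrt a}f_r\big)\,da.$$
This gives the trace identity, because $f_r=0$ on $X$.

For $v>0$, Gaussian integration by parts and Bessel's inequality give
$$r^2\|\nabla^2M_vf_r(x)\,\Gamma\|_F\le\frac{r^2}v\big(M_v|\nabla f_r|^2(x)\big)^{1/2}\le \frac{Cr}v\big(M_vf_r(x)\big)^{1/2}.$$
If $\eta^5\le v\le\eta^{-1}$, round $v$ up to a power of two $w$. Comparing densities gives $M_vf_r\le2^JM_wf_r$, so the right side is at most $C\kappa(x)$. If $v<\eta^5$, then
$$M_vf_r(x)\le\mathbb P\{v|g|>r/2\}\le C(v/r)^4,$$
so the right side is at most $C\eta$. Now integrate and sum. ∎

Let $T=2p$. For $t=0,\dots,T$, put $\varepsilon_t=2^t\eta$ and
$$X_t=\{x\in X:\kappa(x)\le\varepsilon_t\},\qquad |v|_t^2=\langle(I+S/\varepsilon_t^2)^{-1}v,v\rangle.$$
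Equivalently, $|v|_t^2$ is the minimum of $|a|^2+|u|^2$ over representations $v=a+\varepsilon_t^{-1}\Gamma u$. The sets and the norms both increase with $t$. Also $X_T=X$, $|v|_t\le|v|$ and $|\Gamma u|_t\le\varepsilon_t|u|$.

**Lemma 2.8 (Packing bound).** *Let $\eta^2/2\le\rho\le1$ and $R\ge1$. If $Z\subset X_t$ is $\rho$-separated and has diameter at most $R\rho$ in the norm $|\cdot|_t$, then $|Z|\le(2R)^C$.*

*Proof.* Fix $z_0\in Z$. Write each $z\in Z$ as $z_0+a_z+\varepsilon_t^{-1}\Gamma u_z$, with $|a_z|,|u_z|\le R\rho$. Let $r$ be the largest power of two not exceeding $\rho/(16\sqrt J)$, and let $w=r/(2\varepsilon_t)$. This pair occurs in the sum defining $\kappa$, so $M_wf_r(z)\le1/4$.

Hence, with probability at least $1/2$, both $|g|\le2\sqrt J$ and $\operatorname{dist}(z+w\Gamma g,X)\le2r$. It follows that
$$\Omega_z=\{u\in\mathbb R^J:\ |u-u_z|\le r\sqrt J,\ \operatorname{dist}(z_0+a_z+\varepsilon_t^{-1}\Gamma u,X)\le2r\}$$
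has volume at least $c\rho^J$. All these sets lie in $B(0,2R\rho)$.

If $u\in\Omega_z\cap\Omega_{z'}$ with $z\neq z'$, then $|u_z-u_{z'}|\le\rho/8$, and so $|a_z-a_{z'}|\ge7\rho/8$. The sets $\Omega_z$ containing a given $u$ therefore yield a $(\rho/2)$-separated subset of $X$ of Euclidean diameter at most $3R\rho$. By (1.2) there are at most $(2R)^C$ of them. Comparing volumes finishes the proof. ∎

### 2.4 Implications of the packing bound

Let $t(x)$ be the least $t$ with $x\in X_t$. Give each pair $x,y\in X$ the length $|x-y|_{\max(t(x),t(y))}$, and let $d_*$ be the resulting shortest-path metric. Then
$$|x-y|_0\le d_*(x,y)\le|x-y|,\qquad d_*(x,y)\le|x-y|_t\ \text{ on }X_t.$$
In this subsection Lipschitz constants refer to $d_*$. Call a pair *good* if $d_*(x,y)\ge|x-y|/2$.

**Lemma 2.9.** *For $\eta^2\le\rho\le1$ there is a partition of unity $(\varphi_\nu)$ on $X$ with the following properties.*

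1. *Each support has $d_*$-diameter at most $6\rho$, and $\sum_\nu|\varphi_\nu(x)-\varphi_\nu(y)|\le CT\,d_*(x,y)/\rho$.*
2. *The indices can be colored with $k_0\le C$ colors so that distinct indices of one color have supports at Euclidean distance greater than $\rho/(2T)$.*
3. *For each $R\ge T$, the indices can be given at most $R^C$ labels so that distinct indices with one label have supports at Euclidean distance greater than $16R\rho$.*

*Proof.* Put $\alpha=\rho/(2T)$ and
$$\ell(x)=\min_{y\in X}\big(t(y)+d_*(x,y)/\alpha\big),\qquad \chi_t(x)=(1-|\ell(x)-t|)_+.$$
Then $\ell$ is $1/\alpha$-Lipschitz, $0\le\ell(x)\le t(x)$, and $\sum_t\chi_t=1$. By Lemma 2.8, we may take the smooth partition $(\psi_{t,z})$ of $X_t$ at scale $\rho$ in the norm $|\cdot|_t$. Define $\varphi_{t,z}=\chi_t\psi_{t,z}$.

Suppose $\chi_t(x)>0$. Then $t\le t(x)$. The minimizer defining $\ell(x)$ lies in $X_t$, at $d_*$-distance at most $\rho/2$ from $x$. Follow a shortest path toward it, and stop at the first point $y\in X_t$. Every link used has an endpoint outside $X_t$, so $|x-y|_t\le d_*(x,y)\le\rho/2$.

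Therefore $\sum_z\psi_{t,z}(x)=1$, and $(\varphi_{t,z})$ is a partition of unity. If also $\psi_{t,z}(x)>0$, then $d_*(x,z)\le\rho/2+|y-z|_t\le3\rho$.

It suffices to check the Lipschitz bound on a single link $x,y$. Every $t$ active at either end is at most $\max(t(x),t(y))$. So $|x-y|_t$ is at most the length of the link, and the product rule gives (1).

For (2), color each net greedily so that points of one color are more than $5\rho$ apart in $|\cdot|_t$. Lemma 2.8 bounds the number of colors. Append $t\bmod3$ to the color. This suffices, since values of $t$ active at points within distance $\alpha$ differ by at most two. For (3), use separation $(16R+4)\rho$ and append $t$ itself. ∎

**Lemma 2.10 (Windows and merging).** *Let $\eta^2\le\rho\le1$. There are an integer $C_1\ge1$ and a number $K$ with $4T\le K\le CT$, both independent of $\rho$, such that the following hold.*

(a) *For $R\ge T$ there is an $R^{C_1}$-Lipschitz map $W:X\to\mathbb R^{2k_0}$, bounded by $R^{C_1}\rho$, with $|W(x)-W(y)|\ge|x-y|$ for all good pairs whose distance lies in $[16\rho,16R\rho]$.*

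(b) *Let $H:X\to\mathbb R^{k+k_0}$ and $G:X\to\mathbb R^k$ be $\Lambda$-Lipschitz. There is a $K\Lambda$-Lipschitz map $H^+:X\to\mathbb R^{k+k_0}$ such that $|H^+-H|\le K\Lambda\rho+\sup|G|$ and*
$$|H^+(x)-H^+(y)|\ge\tfrac12|G(x)-G(y)|\quad\text{whenever }|x-y|\le\rho/(2T).$$

*Proof.* (a) Write the labels as $n_\nu\in\{1,\dots,N\}$, with $N\le R^C$. For each color form the planar vector $\sum\varphi_\nu(x)(1,n_\nu/N)$, summing over that color.

Consider a pair as in the statement. Some $\varphi_\nu(x)$ is at least $1/k_0$, and $\varphi_\nu(y)=0$ because $d_*(x,y)\ge8\rho$. At most one function of the same color is active at $y$, and its label is different. So the planar vectors of this color at $x$ and $y$ differ by at least $c/N$. Concatenate the colors and multiply by $CNR\rho$.

(b) Choose $x_\nu$ in the support of each nonzero $\varphi_\nu$, and put
$$\bar H=\sum_\nu\varphi_\nu H(x_\nu),\qquad E=\rho\sum_\nu\varphi_\nu\, e_{\operatorname{color}(\nu)}\in\mathbb R^{k_0}.$$
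Then $|\bar H-H|\le6\Lambda\rho$. For $d_*(x,y)\le\rho$ we have
$$|\bar H(x)-\bar H(y)|\le7\Lambda\rho\sum_\nu|\varphi_\nu(x)-\varphi_\nu(y)|.$$
Together these bounds show that $\bar H$ is $CT\Lambda$-Lipschitz.

If $|x-y|\le\rho/(2T)$, each color has at most one function active at $x$ or $y$. The right side is then at most $C_2\Lambda|E(x)-E(y)|$. Take $H^+=\bar H+(G,\,2C_2\Lambda E)$. On such a pair, the increment of $\bar H$ has at most half the norm of the increment of the second summand. ∎

We now merge windows hierarchically, in the manner of Bentley and Saxe [4].

**Proposition 2.11.** *There are $k\le Cs$ and $\Lambda\le p^{Csp^{1/s}}$, independent of $L$, and a $\Lambda$-Lipschitz map $H:X\to\mathbb R^k$ bounded by $\Lambda$, such that $|H(x)-H(y)|\ge|x-y|$ for all good pairs with $\eta\le|x-y|\le1$.*

Since $2\le s\le\log p$, we have $sp^{1/s}\le2\sqrt p$. So every quantity of the form $p^{Csp^{1/s}}$ is at most $\eta^{-1/8}$.

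*Proof.* Put $q=\lceil p^{1/s}\rceil$, $R=K^{qs}$, $\Lambda_h=R^{C_1}K^{qh}$ and $\Delta=R^{C_1+3}$. Fix $a\in\{1,\dots,3(C_1+3)\}$ and let $\rho_i=R^{-a}\Delta^{-3i}/16$. Keep the indices $i\ge0$ whose *window* $[16\rho_i,16R\rho_i]$ meets $[\eta,1]$. There are at most $p\le q^s$ of them, and they satisfy $\eta^2\le\rho_i\le1$.

We claim the following for $0\le h\le s$. Any run of at most $q^h$ consecutive indices, starting at $i_0$, admits a map into $\mathbb R^{(h+2)k_0}$ that is $\Lambda_h$-Lipschitz and bounded by $\Lambda_h\rho_{i_0}$. Its increments are at least $4^{-h}|x-y|$ on good pairs in the windows of the run.

For $h=0$ this is Lemma 2.10(a). For $h\ge1$, split the run into at most $q$ shorter runs and take their maps. Pad the first with $k_0$ zero coordinates. Merge the others into it in order by Lemma 2.10(b), using $\rho=\Delta\rho_i$ for a run that starts at $i$.

Each merge multiplies the Lipschitz bound by $K$. It keeps half of the lower bound of the new map, because $\Delta\ge32TR$. It changes the accumulated map by at most $2\Lambda_s\Delta\rho_i\le\rho_{i-1}/\Delta$. Hence all later merges together change the increment of a pair in an earlier window by at most $|x-y|/\Delta\le4^{-h}|x-y|$. The same estimate gives the uniform bound, and the claim follows.

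Take $h=s$, concatenate over $a$, and multiply by $4^s$. The windows then cover $[\eta,1]$. ∎

### 2.5 One refinement step

**Lemma 2.12.** *Let $B\in\mathbb R^{d\times d}$ be symmetric and let $G\in\mathbb R^{k\times d}$, with $k\le p$ and $\|B\|,\|G\|\le p^{-2}$. Then*
$$\Phi\begin{pmatrix}L(I-B)\\G\end{pmatrix}\le\Phi(L)-2p\operatorname{tr}(SB)+Cp^2\big(\|B\Gamma\|_F^2+\|G\Gamma\|_F^2\big)+C\eta.$$

*Proof.* Let $Q=L^\top L$ have orthonormal eigenvectors $e_i$ and eigenvalues $\mu_i\le1$. The left side is $\operatorname{tr}(Q+E)^p$, where $E=-BQ-QB+BQB+G^\top G$. The rank bounds give $\|E\|_F\le1/p$. Also $|Ee_i|\le3|Be_i|+|Ge_i|$.

A term of the expansion with $l\ge2$ factors $E$ has the form $\operatorname{tr}(Q^{a_1}E\cdots Q^{a_l}E)$, with $\sum a_j=p-l$. Expand it in the eigenbasis, and apply the weighted arithmetic–geometric mean inequality to the eigenvalues. With $\bar E$ the entrywise absolute value of $E$ in this basis, the term is at most
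$$\sum_i\mu_i^{p-l}(\bar E^l)_{ii}\le p^{2-l}\sum_i\mu_i^{p-l}|Ee_i|^2.$$
Since $\binom pl\le p^2\binom{p-2}{l-2}$, these terms total at most $p^2\sum_i(\mu_i+1/p)^{p-2}|Ee_i|^2$. The terms with one factor $E$ total
$$-2p\operatorname{tr}(SB)+p\sum_i\mu_i^{p-1}\big(|LBe_i|^2+|Ge_i|^2\big).$$

In both sums, the indices with $\mu_i<1/4$ contribute at most $C\eta$. For the other indices, both weights are at most $C\mu_i^p$. Finally, $\sum_i\mu_i^p|Be_i|^2=\|B\Gamma\|_F^2$, and likewise for $G$. ∎

Set $\theta=1/(2p^5\Lambda)$, so that $\theta\ge\eta^{1/4}$.

**Proposition 2.13.** *There is a $C^1$ map $h:\mathbb R^d\to\mathbb R^k$ with the following properties.*

1. *On $\mathbb R^d$, $|h|\le1$ and both $h$ and $h'$ are $\eta^{-15}$-Lipschitz. On $X$, the map $h$ is $1$-Lipschitz.*
2. *If $x,y\in X$, $\eta\le|x-y|\le1$ and $|L(x-y)|\le|x-y|/4$, then $|h(x)-h(y)|\ge\theta|x-y|$.*
3. *With $b$ from Lemma 2.7, every $x\in X$ satisfies*
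$$\Phi\begin{pmatrix}L(I-b'(x))\\h'(x)\end{pmatrix}\le\Phi(L)+C\eta.$$

*Proof.* Take the smooth partition $(\psi_z)$ of $X$ at scale $\eta^7$. Let $t_z$ be the largest value of $t(x)$ on $X\cap B(z,2\eta^7)$. On this set $\kappa$ varies by at most $\eta$, so $\varepsilon_{t_z}\le2(\kappa(x)+\eta)$ at each of its points.

Let $H$ be the map of Proposition 2.11. Restrict each coordinate to $X_{t_z}$, extend it, truncate it to $[-\Lambda,\Lambda]$, and regularize it with $\delta=\eta^8$, all in the norm $|\cdot|_{t_z}$. This gives maps $H_z$ with
$$|H_z'(x)v|\le\sqrt k\,\Lambda|v|_{t_z},\qquad |H_z-H|\le\sqrt k\,\Lambda\eta^8\ \text{ on }X_{t_z}.$$
Put $h=(p^5\Lambda)^{-1}\sum_z\psi_zH_z$. The global bounds in (1) follow from the product rule. The bound on $X$ follows from
$$p^5\Lambda\,(h(x)-h(y))=\sum_z\psi_z(x)(H_z(x)-H_z(y))+\sum_z(\psi_z(x)-\psi_z(y))(H_z(y)-H(y)).$$

For (2), the component of $x-y$ along eigenvectors of $L^\top L$ with eigenvalue above $1/4$ has norm at most $|x-y|/2$. On the other eigenvectors, $S\le4^{-p}=\varepsilon_0^2$. Hence $|x-y|_0^2\ge\frac38|x-y|^2$, and the pair is good. The regularization changes its increment by less than $\eta/2$, which gives (2).

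For (3), use $\sum_z\nabla\psi_z=0$ on $X$ to obtain
$$\|h'(x)\|\le p^{-4},\qquad \|h'(x)\Gamma\|_F\le p^{-4}(\kappa(x)+\eta).$$
By Lemmas 2.7 and 2.12, the change in $\Phi$ is at most
$$-2p^{-5}\kappa(x)^2+Cp^{-6}\kappa(x)^2+C\eta\le C\eta.\qquad ∎$$

The next proposition is the step that we iterate.

**Proposition 2.14.** *There is $m\le Cs$ with the following property. Suppose that $F:\mathbb R^d\to\mathbb R^m$ has a $(1/r)$-Lipschitz derivative and that $\Phi(F')\le A\le1/2$ on $X$. Then there is $F^+:\mathbb R^d\to\mathbb R^m$ such that:*

1. *Its derivative is $1/(\eta^{24}r)$-Lipschitz, and $\Phi((F^+)')\le A+\sqrt\eta$ on $X$.*
2. *On $X$, the map $F^+-F$ is $C$-Lipschitz and bounded by $\eta r$.*
3. *If $x,y\in X$ and $\eta^9r\le|x-y|\le\eta^8r$, then $|F^+(x)-F^+(y)|\ge\theta^2|x-y|$.*

*Proof.* By scaling, assume $r=1$.

*Step 1: lowering the rank.* Take the smooth partition $(\psi_z)$ of $X$ at scale $\eta$. For each $z$, apply Lemma 2.6 with $K=\eta^2$ to the image under $F'(z)$ of an $\eta^5$-net of $X\cap B(z,2\eta)$. Here $N\le\eta^{-C}$ by (1.2), and $(2m)^m\le\eta^{-1}$. So a choice of $j$ depending only on $\lambda$ gives $\tau\ge\eta^3$.

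Let $P_z(y)=\mathbb EP(y+\eta^5g)$, with $g$ standard Gaussian in $\mathbb R^m$. This map is $1$-Lipschitz. Its derivative $\eta^{-5}\,\mathbb E[P(y+\eta^5g)g^\top]$ is $\eta^{-5}$-Lipschitz. For $x\in X\cap B(z,2\eta)$, the point $y=F'(z)x$ is within $\eta^5$ of some $y_i$. Lemma 2.6 then gives
$$|P_z(y)-y|\le2\eta^2,\qquad \|\Pi_iP_z'(y)\|\le Cm\eta^5/\tau\le\eta.$$
Define
$$F_1(x)=F(x)+\sum_z\psi_z(x)\big(P_z(F'(z)x)-F'(z)x\big).$$
Each bracket is $2$-Lipschitz, and so is at most $C\eta$ on the support of $\psi_z$. Thus $F_1-F$ is $C$-Lipschitz and $F_1'$ is $\eta^{-6}$-Lipschitz. Also $|F_1-F|\le2\eta^2$ on $X$.

At $x\in X$, the derivative $F_1'(x)$ is within $C\eta$ of a convex combination of boundedly many matrices $(I-\Pi_i)P_z'(y)F'(z)$. This combination has $\Phi\le A$ and rank at most $J:=Cj$.

*Step 2: separating pairs.* Now let $(\psi_z)$ be the smooth partition at scale $\eta^7$. By Step 1 there are matrices $L_z$ of rank at most $J$, with $\Phi(L_z)\le A$ and $\|F_1'-L_z\|\le C\eta$ on $B(z,2\eta^7)$. Let $b_z,h_z$ be the maps of Proposition 2.13 for $L_z$ and the set $\eta^{-8}X$.

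Choose isometric embeddings $\iota_z:\mathbb R^k\to\mathbb R^m$ as follows. Whenever $|z-z'|\le4\eta^7$, the range of $\iota_z$ is to be orthogonal to that of $L_{z'}$, and also to that of $\iota_{z'}$ if $z'\ne z$. A greedy choice succeeds with $m=C(J+k)$. Put
$$F^+(x)=F_1(x)+\eta^8\sum_z\psi_z(x)\big(\iota_zh_z(\eta^{-8}x)-L_zb_z(\eta^{-8}x)\big).$$
Property (2) and the smoothness bound follow from the product rule. On $X$, up to an error of norm $C\eta$,
$$(F^+)'(x)=\sum_z\psi_z(x)\big[L_z(I-b_z'(\eta^{-8}x))+\iota_zh_z'(\eta^{-8}x)\big].$$
Each bracket has $\Phi\le A+C\eta$. By convexity so does the sum, and the error adds at most $Cpm\eta$. This proves (1).

For a pair in (3), put $v=x-y$. Let $\delta b_z$ and $\delta h_z$ be the increments of $\eta^8b_z(\eta^{-8}\cdot)$ and $\eta^8h_z(\eta^{-8}\cdot)$. Up to an error $C\eta|v|$,
$$F^+(x)-F^+(y)=\sum_z\psi_z(x)L_z(v-\delta b_z)+\sum_z\psi_z(x)\,\iota_z\delta h_z.$$
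The first sum and the individual terms of the second are mutually orthogonal. Pick $z$ with $\psi_z(x)\ge c$.

If $|L_zv|>|v|/4$, the first sum has norm at least $|v|/8$, since all active $L_{z'}$ are within $C\eta$ of $L_z$. Otherwise, the $z$-term of the second sum has norm at least $c\theta|v|$. As $\theta\ge\eta^{1/4}$, this proves (3). ∎

### 2.6 Putting it together

*Proof of Theorem 1.1.* For bounded $n$ the claim is trivial when $c$ is small. Otherwise, let $N$ be the largest power of two with $N^7\le\log\log n$, and take the set of Lemma 2.2. Suppose that it has an embedding with $D\le c_0N^{1/m}$. The root node has $\Psi\ge0$. Applying Lemma 2.4 $k$ times gives a node with $\Psi\ge3$, which contradicts $\Psi\le2$. ∎

*Proof of Theorem 1.2.* Fix $r_0>0$, and put $r_i=\eta^{24i}r_0$ and $I=\lceil\log_2n\rceil$. Starting from $F_0=0$, apply Proposition 2.14 at the scales $r_i$ to obtain $F_1,\dots,F_I$. This is allowed because $I\sqrt\eta\le1/2$. On $X$ we have $|F_I-F_i|\le2\eta r_i$.

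If $r_{i+1}<|x-y|\le r_i$, the increment of $F_i$ is at most $2|x-y|$. That of $F_{i+1}-F_i$ is at most $C|x-y|$, and that of the remainder is at most $4\eta r_{i+1}$. Distances at most $r_I$ need only the first bound, and distances above $r_0$ need only $|F_I|\le2\eta r_0$. So $F_I$ is $C$-Lipschitz on $X$. Its increments are at least $\frac12\theta^2|x-y|$ for distances in $[\eta^9r_i,\eta^8r_i]$, $i<I$.

It remains to cover all scales. Put $Q=n\eta^{-8}$. For $l\in\mathbb Z$, concatenate the maps obtained from $r_0=\eta^{a-8}Q^{l+1}$, for $a=0,\dots,23$. The result is $C$-Lipschitz, and its image has diameter at most $Q^{l+2}$. It satisfies the lower bound for all distances in $[Q^l,Q^{l+1}]$.

Any two points of the target can be identified by collapsing the slab between them. This operation is $1$-Lipschitz and moves no point by more than their distance. Apply it successively along a spanning forest of the graph that joins points of $X$ at distance at most $Q^{l-1}$. The total displacement is at most $CnQ^{l-1}=C\eta^8Q^l$. We obtain a map $\Theta_l$ that identifies all such pairs. It keeps the properties above, with lower constant $\theta^2/4$.

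Fix $x_0\in X$, and concatenate the four convergent sums
$$\sum_{l\equiv a\ (\mathrm{mod}\ 4)}\big(\Theta_l(x)-\Theta_l(x_0)\big),\qquad a=0,1,2,3.$$
Let $|x-y|\in[Q^l,Q^{l+1}]$. Terms with index at least $l+2$ have zero increment, and those with index at most $l-2$ contribute at most $2Q^l$. So the map is $C$-Lipschitz. In the sum containing $\Theta_l$, the other terms contribute at most $2Q^{l-2}$. So the increment is at least $\theta^2|x-y|/8$.

After rescaling, we have an embedding in dimension $96m\le Cs$ with distortion $C\theta^{-2}\le p^{Csp^{1/s}}$. Since $p\le C\log\log n$, the theorem follows. ∎

## 3 Conclusion

We asked how much stable measurement of a doubling Euclidean set can cost, when the cost is $m\log(2D)$. The worst case is $(\log\log\log n)^{\Theta(1)}$, compared with $\Theta(\log\log n)$ for general doubling metrics. The packing obstruction of [6] survives the doubling hypothesis, but a set must be extremely large to carry it.

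Our bounds do not determine the exponent between $1$ and $3$ in Corollary 1.3, nor the full trade-off between $m$ and $D$. In a large fixed dimension, the worst-case distortion lies between $(\log\log n)^{c/m}$ and $\exp\big((\log\log n)^{C/m}\big)$. For bounded distortion, Theorem 1.1 gives $m\ge c\log\log\log n$, and we do not prove a matching upper bound.
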